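\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}
{\par\addvspace{0.3cm}\noindent{\rm Proof. }}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.25cm}}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\iy}{\infty}
\newcommand{\iv}{^{-1}}
\newcommand{\ovl}{\overline}
\newcommand{\HC}{H^\infty+C}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{The inverse spectral problem for Toeplitz operators}
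\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Widom and Douglas, the spectrum and the essential spectrum of a
Toeplitz operator on $H^2$ are connected. We show that nothing more can be said.
Every plane continuum is such a spectrum, and the semi-Fredholm domain and the
indices, finite or infinite, can be prescribed at will, provided that the
resulting essential spectrum is connected.
\end{abstract}

\section{Introduction}

The subject of this paper is the spectrum of the Toeplitz operator
\begin{equation}
T(\phi):f\mapsto P(\phi f),\qquad f\in H^p,\quad 1<p<\iy .
\end{equation}
Here $H^p$ is the Hardy space on the unit circle $\T$, $P$ is the Riesz
projection, and the symbol $\phi$ belongs to $L^\iy=L^\iy(\T)$. We write $\D$
for the open unit disc and $C$ for $C(\T)$, and we put $QC=(\HC)\cap\ovl{(\HC)}$.

An operator $A$ is {\em semi-Fredholm} if its range is closed and its kernel or
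its cokernel has finite dimension. Its index,
$\ind A=\dim\ker A-\dim\ker A^*$, lies in $\Z\cup\{\pm\iy\}$. By a {\em spectral
picture} (cf.\ \cite{Pe}) we mean a pair $(W,\nu)$ such that
\begin{itemize}
\item[(i)] $W$ is a nonempty compact subset of $\C$,
\item[(ii)] $\nu:\C\setminus W\to\Z\cup\{\pm\iy\}$ is constant on each component
of $\C\setminus W$ and is zero on the unbounded component.
\end{itemize}
Every bounded operator $A$ on an infinite dimensional Banach space has a spectral
picture: $W$ is the set of all $\lambda$ for which $A-\lambda I$ is not
semi-Fredholm, and $\nu(\lambda)=\ind(A-\lambda I)$. The essential spectrum
$\sigma_e(A)$ is then the compact set
\begin{equation}\label{f.K}
K=W\cup\{\lambda\notin W:\nu(\lambda)=\pm\iy\}.
\end{equation}

Answering a question of Halmos, Widom proved that the spectrum of $T(\phi)$ is
connected, first on $H^2$ \cite{W1} and then on $H^p$ \cite{W2}. Douglas
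\cite[Ch.~7]{D} proved that the essential spectrum on $H^2$ is connected too.
This leaves the converse question: which connected sets, and which indices,
actually occur? For Hankel operators the possible spectra were found by
Mart\'\i nez-Avenda\~no and Treil \cite{MT}. They are the compact sets containing
the origin. For Toeplitz operators we know of no answer beyond the following
classical examples (see \cite{BS,D} for the underlying theory). Continuous
symbols give all locally connected continua. Analytic symbols give the closures
of bounded domains. A continuum which does not separate the plane is the spectrum
of the operator generated by its exterior conformal map. A general continuum,
however, is not a curve, and it may have infinitely many holes as well as points
which lie on the boundary of no complementary component.

Our aim is to solve this problem completely. The main result, Theorem
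\ref{t.main}, says that $(W,\nu)$ is the spectral picture of a Toeplitz operator
on $H^2$ if and only if the set (\ref{f.K}) is connected. A single symbol serves
for all $H^p$, and it lies in $QC$ if all indices are finite. In the last section
we deduce that each essentially normal operator with connected essential spectrum
is unitarily equivalent to a compact perturbation of a Toeplitz operator. We also
describe the norm closure of the set of operators similar to Toeplitz operators.

\section{Basic facts}

Let $p\iv+q\iv=1$. We identify the dual of $H^p$ with $H^q$, so that
$T(\phi)^*=T(\ovl\phi)$. The following results hold on every $H^p$ and can be
found in \cite[Ch.~2]{BS}.
\begin{itemize}
\item[(A)] If $T(\phi)$ is semi-Fredholm, then $\phi$ is invertible in $L^\iy$.
\item[(B)] If $\phi\ne0$, then $T(\phi)$ or $T(\phi)^*$ has a trivial kernel
(Coburn's lemma).
\item[(C)] The set $\HC$ is a closed subalgebra of $L^\iy$. The operator
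$T(\phi\psi)-T(\phi)T(\psi)$ is compact if $\psi\in\HC$ or $\ovl\phi\in\HC$.
\item[(D)] If $\phi\in C$ has no zeros, then $T(\phi)$ is Fredholm with index
$-\wind\phi$.
\end{itemize}
We also use that the index is constant on each component of the semi-Fredholm
domain.

Finally, we need Gabriel's inequality \cite{Ga}. If $\Gamma$ is a convex curve in
$\ovl\D$ and $h$ is analytic in a neighborhood of $\ovl\D$, then
\begin{equation}\label{f.Gab}
\int_\Gamma|h|^s\,|dz|\le2\int_\T|h|^s\,|dz|,\qquad 0<s<\iy .
\end{equation}

\section{Functions which are analytic on caps}

Let $E\subseteq\T$ be a closed set with at least three points, let $\Pi=\conv E$,
and let $\Gamma$ be the boundary of $\Pi$. Each component of $\T\setminus E$ is
an open arc. Together with its chord it bounds an open circular segment $\Delta$,
which we call a {\em cap} of $E$. We denote the arc by $I_\Delta$ and the chord
without its endpoints by $S_\Delta$. The diameters of the caps tend to zero, and a
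compact subset of $\D$ meets the closures of only finitely many caps.

\begin{lemma}\label{l.dist}
Let $u\in C(\Gamma)$, $0<r<1$ and $\varepsilon\ge0$. For each cap $\Delta$ let
$\Psi_\Delta$ be a continuous function on $\Delta\cup S_\Delta$ which is analytic
in $\Delta\cap\{|z|>r\}$ and satisfies $|\Psi_\Delta-u|\le\varepsilon$ on
$S_\Delta$. Assume that these functions are uniformly bounded. Let $\psi$ be equal
to $u$ on $E$ and to the radial limit of $\Psi_\Delta$ on $I_\Delta$. Then
$\dist(\psi,\HC)\le2\varepsilon$.
\end{lemma}
\begin{proof}
The radial limits exist almost everywhere by Fatou's theorem. Let $v$ be the
function on $\Gamma$ which equals $u$ on $E$ and $\Psi_\Delta$ on $S_\Delta$. Let
$h$ be a polynomial with $\frac1{2\pi}\int_\T|h|\,|dt|\le1$, and let $n\ge1$.
Cauchy's theorem in $\Delta\cap\{|z|>r\}$ gives
$$
\int_{I_\Delta}\psi\,t^nh\,dt-\int_{S_\Delta}v\,z^nh\,dz
=\int_{\partial(\Delta\cap\{|z|<r\})}\Psi_\Delta\,z^nh\,dz .
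$$
The right hand side vanishes for all but finitely many caps, and it is $O(r^n)$
uniformly in $h$. Summing over the caps we get
$$
\int_\T\psi\,t^nh\,dt=\int_\Gamma v\,z^nh\,dz+O(r^n).
$$
Given $\delta>0$, choose a polynomial $Q$ in $z$ and $\bar z$ with
$|u-Q|\le\delta$ on $\Gamma$. By (\ref{f.Gab}),
$$
\frac1{2\pi}\Big|\int_\Gamma(v-Q)\,z^nh\,dz\Big|\le2(\varepsilon+\delta).
$$
By Green's formula,
$$
\Big|\int_\Gamma Q\,z^nh\,dz\Big|
\le2\,\max_{\ovl\D}|\bar\partial Q|\iint_\D|z|^n|h|\,dA=O(1/n)
$$
uniformly in $h$. The supremum of $\frac1{2\pi}|\int_\T\psi\,t^nh\,dt|$ over all
$h$ as above equals $\dist(t^n\psi,H^\iy)$. Since $t^{-n}H^\iy\subset\HC$, the
assertion follows on letting $n\to\iy$ and then $\delta\to0$.
\end{proof}

Put $A_r=\{r\le|z|<1\}$. We say that $\Psi$ is {\em $E$-analytic} if, for some
$0<r<1$,
\begin{itemize}
\item[(i)] $\Psi$ is bounded and continuous on $A_r$,
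\item[(ii)] the restriction of $\Psi$ to $\Pi\cap A_r$ extends continuously to $E$,
\item[(iii)] $\Psi$ is analytic in $\Delta\cap\{|z|>r\}$ for each cap $\Delta$.
\end{itemize}
The {\em boundary function} $\psi$ of $\Psi$ is given on $E$ by the extension in
(ii) and on the arcs $I_\Delta$ by radial limits. Multiply $\Psi$ by a continuous
function which is $1$ near $\T$ and $0$ for $|z|\le r$. Then Lemma \ref{l.dist}
with $\varepsilon=0$ shows that $\psi\in\HC$.

If a continuous function $\Psi$ has no zeros in $A_r$, then its winding number
along the circle $|z|=s$ is the same for all $s\in[r,1)$. We denote it by
$\wind\Psi$.

\begin{lemma}\label{l.index}
Let $\Psi$ be $E$-analytic and bounded away from zero on some $A_r$. Then
$T(\psi)$ is Fredholm on $H^p$, and $\ind T(\psi)=-\wind\Psi$.
\end{lemma}
\begin{proof}
Take $r$ so large that (i)--(iii) hold as well, and put $m=\wind\Psi$. The
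function $z^{-m}\Psi$ has a continuous logarithm $L$ on $A_r$. Let $\zeta\in E$
and let $B$ be a small disc centered at $\zeta$. The set $B\cap\Pi\cap\D$ is
convex, and on it $z^{-m}\Psi$ is close to a nonzero constant. Hence the
restriction of $L$ to $\Pi\cap A_r$ has a limit at $\zeta$.

It follows that $\exp(\pm L/n)$ is $E$-analytic for every $n\ge1$. The boundary
function $\psi_n$ of $\exp(L/n)$ is therefore invertible in $\HC$, and
$\psi=t^m\psi_n^n$. By (C), the operators $T(\psi_n)$ and $T(\psi)$ are Fredholm,
and
$$
\ind T(\psi)+m=n\,\ind T(\psi_n).
$$
The left hand side is divisible by every $n$, so it is zero.
\end{proof}

\section{Factorization and Fredholm theory}

We now allow some caps to be analytic and others to be antianalytic. Suppose that
each cap of $E$ is labelled as {\em positive} or {\em negative}. A function
$\Phi$ on $\D$ is called {\em admissible} if
\begin{itemize}
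\item[(i)] $\Phi$ is bounded and continuous on $\D$,
\item[(ii)] the restriction of $\Phi$ to $\Pi\cap\D$ extends continuously to $\Pi$,
\item[(iii)] $\Phi$ is analytic in the positive caps and $\ovl\Phi$ is analytic in
the negative caps.
\end{itemize}
Its boundary function $\phi$ is defined as before.

\begin{proposition}\label{p.fred}
Let $\Phi$ be admissible and let $\phi$ be invertible in $L^\iy$. Then the
following holds on every $H^p$.
\begin{itemize}
\item[(a)] If $\Phi$ is bounded away from zero on some $A_r$, then $T(\phi)$ is
Fredholm with index $-\wind\Phi$.
\item[(b)] If $\Phi$ is bounded away from zero on the part of some $A_r$ outside
the positive caps, then $T(\phi)$ is semi-Fredholm. If, in addition, $\Phi$ has
zeros in infinitely many positive caps, then $\ind T(\phi)=-\iy$.
\item[(c)] Assertion {\rm(b)} remains true with ``negative'' in place of
``positive'' and $+\iy$ in place of $-\iy$.
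\end{itemize}
\end{proposition}
\begin{proof}
Part (c) follows from (b), applied to $\ovl\Phi$ on $H^q$. We treat (a) and (b)
together.

In both cases $\Phi$ has no zeros on $E$. Extend $\Phi|_E$ continuously to $\T$.
The zeros of the extension form a compact subset of finitely many arcs $I_\Delta$,
and we can remove them by changing the extension on compact subarcs. By Tietze's
theorem there is thus a function $\Phi_0\in C(\ovl\D)$ which equals $\Phi$ on
$\Pi$ and has no zeros on $\T$.

Let $\Phi_+$ be equal to $\Phi$ in the positive caps and to $\Phi_0$ elsewhere.
Define $\Phi_-$ likewise with the negative caps. Let $E_+$ and $E_-$ be obtained
from $\T$ by deleting the arcs of the positive and of the negative caps,
respectively. Then $\Phi_+$ is $E_+$-analytic, $\ovl{\Phi}_-$ is $E_-$-analytic,
and $\Phi\Phi_0=\Phi_-\Phi_+$ on $\D$. For the boundary functions this gives
\begin{equation}\label{f.fact}
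\phi=\phi_-\,\phi_0\iv\,\phi_+,\qquad
\ovl{\phi}_-\in\HC,\quad\phi_0\iv\in C,\quad\phi_+\in\HC .
\end{equation}
By (C),
\begin{equation}\label{f.prod}
T(\phi)=T(\phi_-)\,T(\phi_0\iv)\,T(\phi_+)+\mbox{compact}.
\end{equation}
In both cases $\Phi_-$ is bounded away from zero near $\T$. Lemma \ref{l.index},
applied to the adjoint, shows that $T(\phi_-)$ is Fredholm with index
$-\wind\Phi_-$. By (D), $T(\phi_0\iv)$ is Fredholm with index $\wind\Phi_0$.

(a): Here Lemma \ref{l.index} applies to $\Phi_+$ too, and (\ref{f.prod}) gives
$$
\ind T(\phi)=-\wind\Phi_-+\wind\Phi_0-\wind\Phi_+=-\wind\Phi .
$$

(b): The function $\phi_+$ is invertible in $L^\iy$, and
$T(\phi_+\iv)T(\phi_+)-I$ is compact by (C). Hence $T(\phi_+)$ has closed range
and finite dimensional kernel, and by (\ref{f.prod}) so does $T(\phi)$. It remains
to show that $T(\phi_+)$ is not Fredholm if $\Phi(z_n)=0$ for points $z_n$ lying
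in distinct positive caps $\Delta_n$. Passing to a subsequence, we may assume that
these caps shrink to a point $\zeta\in E$.

Let $\delta_n$ be the distance from $z_n$ to the line containing $S_{\Delta_n}$.
We claim that
\begin{equation}\label{f.far}
\delta_n\ge(1-|z_n|)/3\qquad\mbox{for all large }n .
\end{equation}
Suppose that this fails for some $n$, and let $z'$ be the point of the line
nearest to $z_n$. Then $\rho=1-|z'|>2\delta_n$. One half of the disc
$|z-z'|<\rho$ lies in $\Delta_n$, and its diameter lies in $S_{\Delta_n}$. The
harmonic measure of this diameter in the half disc, seen from $z_n$, is at least
$1-\frac4\pi\arctan\frac12>\frac13$. The two-constants theorem yields
$$
|\Phi(\zeta)|=|\Phi(z_n)-\Phi(\zeta)|
\le\Big(\sup_{S_{\Delta_n}}|\Phi-\Phi(\zeta)|\Big)^{1/3}
\Big(2\sup_\D|\Phi|\Big)^{2/3}.
$$
Since $\Phi$ is continuous on $\Pi$ and $\Phi(\zeta)\ne0$, this is impossible for
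large $n$. Thus (\ref{f.far}) holds.

Let $\Gamma_+$ be the boundary of $\conv E_+$ and put $k_n(z)=(1-\bar z_nz)\iv$.
For $z\in\Gamma_+$ we have $|z-z_n|\ge\delta_n$. Hence, for large $n$,
\begin{equation}\label{f.ker}
|1-\bar z_nz|\le2(1-|z_n|)+|z-z_n|\le7|z-z_n|,\qquad z\in\Gamma_+ .
\end{equation}
Let $f$ be a polynomial. Because $\Phi(z_n)=0$, the function $\Phi f/(z-z_n)$ is
bounded and analytic in every positive cap. Therefore
\begin{align*}
2\pi i\,\langle T(\phi_+)f,k_n\rangle
&=\int_\T\frac{\phi_+f}{t-z_n}\,dt=\int_{\Gamma_+}\frac{\Phi_0f}{z-z_n}\,dz\\
&=\int_{\Gamma_+}\frac{(\Phi_0-\Phi_0(\zeta))f}{z-z_n}\,dz ,
\end{align*}
where the last step uses that $z_n$ lies outside $\Gamma_+$. From (\ref{f.ker}),
H\"older's inequality and (\ref{f.Gab}) we obtain
$$
\|T(\phi_+)^*k_n\|_{H^q}\le\mbox{const}\cdot
\|(\Phi_0-\Phi_0(\zeta))k_n\|_{L^q(\Gamma_+)} .
$$
Near $\zeta$ the factor $\Phi_0-\Phi_0(\zeta)$ is small, and (\ref{f.Gab}) applies
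to $k_n$. Away from $\zeta$ the functions $k_n$ remain bounded, whereas
$\|k_n\|_{H^q}\to\iy$. So the right hand side is $o(\|k_n\|_{H^q})$. The unit
vectors $k_n/\|k_n\|_{H^q}$ tend weakly to zero. Consequently $T(\phi_+)^*$ is not
Fredholm.
\end{proof}

\section{Construction of the symbol}

Throughout this section $(W,\nu)$ is a spectral picture for which the set $K$ in
(\ref{f.K}) is connected and $W$ has more than one point.

The idea is as follows. If $W$ is the range of a continuous function $g$ on
$[-1,1]$, then the even symbol $g(\Re t)$ has winding number zero about every
point outside $W$, and the spectrum of its Toeplitz operator is $W$. In general, a
curve which visits all of $W$ must cut through the complement of $W$ infinitely
often. We replace each of these cuts by a detour along the boundary of the
component being crossed, parametrized by a conformal map or a covering map. If the
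outward and the return trip take the same detour, the symbol stays even and no
index is created. If they pass on opposite sides of the cut, then the boundary of
the component is encircled.

A {\em crosscut} is an open line segment in $\C\setminus W$ whose two endpoints
belong to $W$. The first lemma is a variant of the usual construction of Peano
curves from the Cantor set.

\begin{lemma}\label{l.curve}
There is a continuous function $g:[-1,1]\to\C$ such that the closed set
$X=g\iv(W)$ contains $\pm1$ and has the following properties.
\begin{itemize}
\item[(a)] On each component $J$ of $[-1,1]\setminus X$ the function $g$ is affine,
and $\sigma_J=g(J)$ is a crosscut.
\item[(b)] Each bounded component of $\C\setminus W$ contains $\sigma_J$ for
infinitely many $J$.
\item[(c)] If an open set $O$ meets $W$, then $X\cap g\iv(O)$ has positive measure.
\end{itemize}
\end{lemma}
\begin{proof}
A bounded component $U$ contains arbitrarily short crosscuts. Indeed, after a
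rotation we may assume that $R=\max_{\ovl U}|w|$ belongs to $\ovl U$. Then the
vertical crosscut through a point $w\in U$ close to $R$ has length at most
$2(R^2-(\Re w)^2)^{1/2}$. Hence we can choose distinct crosscuts, with endpoints
$a_n,b_n$, such that $|a_n-b_n|\to0$ and each bounded component contains
infinitely many of them. (If there are no bounded components, we choose none.) The
set
$$
Z=\{(w,w):w\in W\}\cup\{(a_n,b_n):n\ge1\}\subset W\times W
$$
is compact, and each $(a_n,b_n)$ is an isolated point of it.

Let $X_0\subset[-1,1]$ be a Cantor set which contains $\pm1$ and all of whose
nonempty relatively open subsets have positive measure. As every nonempty compact
metric space is a continuous image of $X_0$, there is a continuous surjection
$\kappa:X_0\to Z$. On $X_0$ let $g$ be the first coordinate of $\kappa$. Then
$g(X_0)=W$, which gives (c).

The set $\kappa\iv(a_n,b_n)$ is open in $X_0$, so it contains both endpoints of
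some complementary interval of $X_0$. Select one such interval for each $n$. Put
$g=b_n$ at its midpoint, and let $g$ be affine on its two halves. On all other
complementary intervals let $g$ be affine. The oscillations of $g$ on the
complementary intervals tend to zero, so $g$ is continuous. Properties (a) and (b)
are clear from the construction.
\end{proof}

We call the intervals $J$ the {\em gaps}. By uniform continuity, only finitely
many of the $\sigma_J$ have length greater than a given positive number. Put
$$
E=\{t\in\T:\Re t\in X\}.
$$
Then $\Pi=\{x+iy:|x|\le1,\ |y|\le\ell(x)\}$, where $\ell(x)=\sqrt{1-x^2}$ on $X$
and $\ell$ is affine on each gap. Each gap $J$ gives rise to an upper cap
$\Delta_J$, with chord $S_J$, and to its mirror image in the real axis. We direct
$S_J$ and $\sigma_J$ by increasing $x$, so that $\Delta_J$ lies to the left of
$S_J$.

For a component $U$ of $\C\setminus W$ put $U^*=U$ if $U$ is bounded and
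$U^*=U\cup\{\iy\}$ otherwise. If $\nu(U)$ is finite, then $U^*$ is a component of
the complement of the continuum $K$ in the Riemann sphere. It is therefore simply
connected, and we let $\pi_U:\D\to U^*$ be a conformal map. This is the only place
where the connectedness of $K$ is used. If $\nu(U)$ is infinite, then $U$ is
bounded, and we let $\pi_U:\D\to U$ be a universal covering map. Finally, we fix a
base point $z_U\in U^*$ which lies on none of the segments $\sigma_J$, taking
$z_U=\iy$ for the unbounded component.

Let $\sigma_J\subset U$, and fix a lift $\tilde\sigma_J$ of $\sigma_J$ under
$\pi_U$. This is a simple analytic arc, both ends of which leave every compact
subset of $\D$. Hence it divides $\D$ into two simply connected domains, its left
{\em side} and its right {\em side}.

\begin{lemma}\label{l.cap}
Let $V$ be a side of $\tilde\sigma_J$ on which $\pi_U$ is bounded. Then there is a
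homeomorphism $\chi:\Delta_J\cup S_J\to V\cup\tilde\sigma_J$ such that
$F=\pi_U\circ\chi$ has the following properties.
\begin{itemize}
\item[(a)] $F$ is analytic in $\Delta_J$ if $V$ is the left side, and antianalytic
if $V$ is the right side.
\item[(b)] $F$ maps $S_J$ homeomorphically onto $\sigma_J$ and preserves the
direction.
\item[(c)] The radial limits of $F$ on the arc of $\Delta_J$ belong to $W$.
\end{itemize}
\end{lemma}
\begin{proof}
By the reflection principle, a conformal map $\chi_0:\D\to V$ extends to a
homeomorphism of $\D\cup\alpha$ onto $V\cup\tilde\sigma_J$, where $\alpha$ is an
open arc of $\T$ \cite[Ch.~6]{Ah}. The set $\T\setminus\alpha$ is not a single
point. Otherwise the bounded analytic function $\pi_U\circ\chi_0$ would have
almost all its boundary values on a line segment and would be constant.

Hence there are both a conformal and an anticonformal map of $\Delta_J$ onto $\D$
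which take $S_J$ onto $\alpha$. Composing $\chi_0$ with the first one if $V$ is the
left side, and with the second one otherwise, we obtain $\chi$ with (a) and (b).

The set $V\cup\tilde\sigma_J$ is closed in $\D$. So $\chi(z)$ leaves every compact
subset of $\D$ as $z$ tends to a point of the arc of $\Delta_J$. If $F$ had a
radial limit in $U$ at such a point, then its lift $\chi$ would have a limit in
$\D$. Thus all radial limits lie in $\partial U\subseteq W$.
\end{proof}

We denote the two functions so obtained by $F_J^{\rm left}$ and
$F_J^{\rm right}$. Both exist if $U$ is bounded, and their values then lie in
$U\subset\conv W$. If $\nu(U)$ is finite, we let $F_J^0$ be the function which
belongs to the side not containing $\pi_U\iv(z_U)$. It exists for the unbounded
component too, and its values again lie in $\conv W$. Indeed, the complement of
$\conv W$ in the sphere is connected, contains $\iy$ and does not meet $\sigma_J$.

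Next we assign a type to each gap $J$ with $\sigma_J\subset U$.
\begin{itemize}
\item If $\nu(U)=-\iy$, all these gaps have type $+$. If $\nu(U)=+\iy$, they all
have type $-$.
\item If $\nu(U)=n$ is finite, we select $|n|$ of these gaps, using Lemma
\ref{l.curve}(b). They have type $+$ if $n<0$ and type $-$ if $n>0$. The remaining
ones have type $0$.
\end{itemize}
For $z\in\Delta_J\cup S_J$ we define
\begin{equation}\label{f.Phi}
\big(\Phi(z),\Phi(\bar z)\big)=\left\{
\begin{array}{ll}
\big(F_J^{\rm left}(z),\,F_J^{\rm right}(z)\big)&\mbox{if $J$ has type $+$,}\\[.6ex]
\big(F_J^{\rm right}(z),\,F_J^{\rm left}(z)\big)&\mbox{if $J$ has type $-$,}\\[.6ex]
\big(F_J^{0}(z),\,F_J^{0}(z)\big)&\mbox{if $J$ has type $0$.}
\end{array}\right.
\end{equation}
Thus $\Phi$ is analytic in both caps over a gap of type $+$ and antianalytic in
both caps over a gap of type $-$. Over a gap of type $0$ there is one cap of each
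kind. We label the caps as positive or negative accordingly.

It remains to define $\Phi$ on the rest of $\Pi$. If $x\in X$, we put
$\Phi(x+iy)=g(x)$. If $x$ lies in a gap $J$, we let $\Phi(x+iy)$ be the affine
function of $y$ which takes the values prescribed by (\ref{f.Phi}) at
$y=\pm\ell(x)$. Note that then $\Phi(x+iy)\in\sigma_J$.

\begin{lemma}\label{l.Phi}
The function $\Phi$ has the following properties.
\begin{itemize}
\item[(a)] $\Phi$ is admissible, and its boundary function $\phi$ has essential
range $W$.
\item[(b)] Let $\nu(U)$ be finite and let $B\subset U$ be compact. Then
$\Phi\iv(B)$ is a compact subset of $\D$.
\item[(c)] Let $\nu(U)=-\iy$ and let $B\subset U$ be compact. Then the part of
$\Phi\iv(B)$ outside the positive caps is a compact subset of $\D$. For
$\nu(U)=+\iy$ the same holds with the negative caps.
\end{itemize}
\end{lemma}
\begin{proof}
(a): All values of $\Phi$ lie in $\conv W$. The restriction of $\Phi$ to $\Pi$ is
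evidently continuous over each gap. Let $z_n\in\Pi$ tend to a point with real part
$x\in X$. We may assume that the real parts of the $z_n$ all lie in $X$, or all
lie in one gap, or lie in distinct gaps. In the first case $\Phi(z_n)\to g(x)$
because $g$ is continuous. In the second case this follows from Lemma
\ref{l.cap}(b). In the third case $\Phi(z_n)$ and $g(\Re z_n)$ lie on a common
crosscut whose length tends to zero, with the same result. So $\Phi$ is continuous
on $\Pi$. Since the caps are locally finite in $\D$, it is also continuous on
$\D$.

We have $\phi(t)=g(\Re t)\in W$ on $E$, and $\phi\in W$ almost everywhere outside
$E$ by Lemma \ref{l.cap}(c). Lemma \ref{l.curve}(c) shows that the essential range
is all of $W$.

(b), (c): The set $\Phi\iv(B)\cap\Pi$ is compact, and it does not meet $E$ because
$\Phi(E)=W$. The caps over a gap $J$ are mapped into the component containing
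$\sigma_J$. Hence only the gaps with $\sigma_J\subset U$ matter, and (c) follows.

Now let $\nu(U)$ be finite. Then $\pi_U$ is a homeomorphism. Therefore $\Phi$ maps
each of the caps in question, together with its chord, homeomorphically onto a
relatively closed subset of $U^*$. The preimage of $B$ in it is thus compact.
Choose a continuum $N\subset U^*$ containing $B$ and $z_U$. If $\sigma_J$ is
shorter than $\dist(N,W)$, then it does not meet $N$. In that case $\pi_U\iv(N)$
lies on the same side of $\tilde\sigma_J$ as $\pi_U\iv(z_U)$, and $F_J^0$ takes no
value in $B$. As all but finitely many of the gaps have type $0$, only finitely
many caps meet $\Phi\iv(B)$. This proves (b).
\end{proof}

If all indices are finite, the symbol has additional regularity. The proof uses
the Cauchy transform of area measure in the manner of Ahlfors and Beurling
\cite{AB} and Alexander \cite{Al}.

\begin{lemma}\label{l.QC}
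If $\nu$ takes only finite values, then $\phi\in QC$.
\end{lemma}
\begin{proof}
In this case $\Phi$ maps each cap $\Delta$ homeomorphically onto a domain
$G_\Delta$, which lies in $U\cap\conv W$ for some component $U$. Fix $\delta>0$.
Only finitely many of the disjoint sets $U\cap\conv W$ have area at least
$\delta$. For each of them take a compact set $B\subset U$ which covers it up to
an area less than $\delta$. By Lemma \ref{l.Phi}(b), only finitely many $G_\Delta$
meet $B$. Hence $\area G_\Delta<\delta$ for all but finitely many caps.

We can therefore choose compact sets $B_\Delta\subset G_\Delta$, only finitely
many of them nonempty, such that the open sets
$O_\Delta=G_\Delta\setminus B_\Delta$ have area less than $\delta$. Put
$$
h_\Delta(w)=w-\frac1\pi\iint_{O_\Delta}\frac{dA(\xi)}{\bar w-\bar\xi}\,,\qquad w\in\C .
$$
This function is continuous, and
$|h_\Delta(w)-w|\le\varepsilon:=2\sqrt{\delta/\pi}$. Moreover,
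$\partial h_\Delta/\partial w=0$ in $O_\Delta$, that is, $h_\Delta$ is
antianalytic there.

Let $\Psi_\Delta=\Phi$ if $\Delta$ is positive and $\Psi_\Delta=h_\Delta\circ\Phi$
if $\Delta$ is negative. All these functions are analytic outside a fixed compact
subset of $\D$. Lemma \ref{l.dist}, with $u=\Phi|_\Gamma$, gives a function $\psi$
with $\dist(\psi,\HC)\le2\varepsilon$, and $\|\phi-\psi\|_\iy\le\varepsilon$. As
$\delta$ was arbitrary, $\phi\in\HC$. The same argument applies to $\ovl\Phi$,
with the roles of the positive and negative caps interchanged.
\end{proof}

\section{The spectral pictures of Toeplitz operators}

We can now prove the main result.

\begin{theorem}\label{t.main}
Let $(W,\nu)$ be a spectral picture and let $K$ be the set {\rm(\ref{f.K})}. The
following statements are equivalent:
\begin{itemize}
\item[(i)] $K$ is connected.
\item[(ii)] $(W,\nu)$ is the spectral picture of a Toeplitz operator on $H^2$.
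\item[(iii)] There is a function $\phi\in L^\iy$ with essential range $W$ such that
$T(\phi)$ has the spectral picture $(W,\nu)$ on $H^p$ for every $1<p<\iy$.
\end{itemize}
If these statements hold and $\nu$ takes only finite values, then the function in
{\rm(iii)} can be chosen in $QC$.
\end{theorem}
\begin{proof}
Obviously (iii) implies (ii), and (ii) implies (i) by Douglas's theorem
\cite[Ch.~7]{D}. Assume (i). If $W$ is a single point, then $\nu=0$ and a constant
symbol will do. Otherwise let $\Phi$ and $\phi$ be as in the preceding section. By
Lemma \ref{l.Phi}(a) and (A), $T(\phi-\lambda)$ is not semi-Fredholm for
$\lambda\in W$.

Let $U$ be a component of $\C\setminus W$ and let $\lambda\in U$. Then
$\Phi-\lambda$ is admissible and $\phi-\lambda$ is invertible in $L^\iy$. Apply
Lemma \ref{l.Phi}(b) or (c) to a small closed disc $B$ centered at $\lambda$. It
follows from Proposition \ref{p.fred} that $T(\phi-\lambda)$ is semi-Fredholm, and
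that it is Fredholm if $\nu(U)$ is finite. The index is constant on $U$, and it is
zero if $U$ is unbounded. For bounded $U$ we compute it at $\lambda=z_U$. Note
that $\Phi$ does not take the value $z_U$ on $\Pi$, nor in the caps belonging to
other components.

Let $\nu(U)=n$ be finite. The value $z_U$ is not taken over the gaps of type $0$.
Over each of the $|n|$ selected gaps it is taken exactly once, because
$\pi_U\iv(z_U)$ lies on exactly one side of $\tilde\sigma_J$. The local degree of
$\Phi$ at such a point is $1$ for type $+$ and $-1$ for type $-$. Since $\Phi$ is
continuous on $\D$, the winding number of $\Phi-z_U$ near $\T$ is the sum of these
local degrees, which is $-n$. Proposition \ref{p.fred}(a) gives
$\ind T(\phi-z_U)=n$.

Let $\nu(U)=-\iy$. For each of the infinitely many gaps $J$ with
$\sigma_J\subset U$, the nonempty set $\pi_U\iv(z_U)$ is disjoint from
$\tilde\sigma_J$, so it meets one of the two sides. Hence $\Phi-z_U$ has a zero in
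one of the two caps over $J$, and both of them are positive. Proposition
\ref{p.fred}(b) gives $\ind T(\phi-z_U)=-\iy$. The case $\nu(U)=+\iy$ follows in
the same way from Proposition \ref{p.fred}(c).

This proves (iii). The last assertion is Lemma \ref{l.QC}.
\end{proof}

By (B), the picture also determines the defect numbers. For $\lambda\notin W$,
$$
\dim\ker T(\phi-\lambda)=\max\{0,\nu(\lambda)\},\qquad
\dim\ker T(\phi-\lambda)^*=\max\{0,-\nu(\lambda)\}.
$$
In particular,
\begin{equation}\label{f.spec}
\sigma(T(\phi))=W\cup\{\lambda\notin W:\nu(\lambda)\ne0\}.
\end{equation}

\section{Spectra, compact perturbations and similarity}

The first consequence is the converse of the theorems of Widom and Douglas. A
{\em hole} of a compact set is a bounded component of its complement.

\begin{corollary}\label{c.spec}\
\begin{itemize}
\item[(a)] Let $1<p<\iy$. A subset of $\C$ is the spectrum of a Toeplitz operator on
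$H^p$ if and only if it is nonempty, compact and connected.
\item[(b)] Two nonempty compact sets $K$ and $L$ are the essential spectrum and the
spectrum of a Toeplitz operator on $H^2$ if and only if $K$ is connected and $L$ is
the union of $K$ and some of its holes.
\end{itemize}
In both cases the symbol can be chosen in $QC$.
\end{corollary}
\begin{proof}
The conditions are necessary by \cite{W2}, \cite{D} and (\ref{f.spec}). Given $K$
and $L$ as in (b), apply Theorem \ref{t.main} with $W=K$, with $\nu=1$ on
$L\setminus K$ and with $\nu=0$ outside $L$. By (\ref{f.spec}) the spectrum is $L$
on every $H^p$. The choice $L=K$ gives (a).
\end{proof}

From now on all operators act on a separable infinite dimensional Hilbert space,
which we identify with $H^2$. Recall that $A$ is {\em essentially normal} if
$A^*A-AA^*$ is compact. Such an operator is Fredholm whenever it is semi-Fredholm.
By the theorem of Brown, Douglas and Fillmore \cite{BDF}, two essentially normal
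operators with the same spectral picture are unitarily equivalent modulo compact
operators.

\begin{corollary}
An essentially normal operator is unitarily equivalent to a compact perturbation
of a Toeplitz operator if and only if its essential spectrum is connected.
\end{corollary}
\begin{proof}
The condition is necessary by Douglas's theorem. Conversely, all indices of the
given operator are finite. By Theorem \ref{t.main} it has the same spectral
picture as some $T(\phi)$ with $\phi\in QC$. This operator is essentially normal
by (C), and the theorem of Brown, Douglas and Fillmore applies.
\end{proof}

For the last application we use the following special case of the similarity orbit
theorem \cite[Theorem 9.2]{AFHV}. Suppose that $A$ and $B$ have the same spectral
picture $(W,\nu)$, that the sets $\sigma_e(B)$ and $\sigma(A)$ have no isolated
points, and that $B-\lambda I$ or its adjoint is injective for each
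$\lambda\notin W$. Then $A$ is a norm limit of operators similar to $B$.

\begin{corollary}
An operator $A$ is a norm limit of operators similar to Toeplitz operators if and
only if both $\sigma(A)$ and $\sigma_e(A)$ are connected.
\end{corollary}
\begin{proof}
In a unital Banach algebra the elements with disconnected spectrum form an open
set, because Riesz idempotents depend continuously on the element. Applying this
in the algebra of all operators and in the Calkin algebra, we see that the
conditions are necessary.

Conversely, let both sets be connected. If $\sigma_e(A)$ has more than one point,
then neither set has isolated points. Theorem \ref{t.main} provides an operator
$B=T(\phi)$ with the same spectral picture as $A$. By (B), the result just quoted
applies.

If $\sigma_e(A)$ is a single point, we may assume that it is the origin. Then
$\sigma(A)$ is countable and connected, so that $\sigma(A)=\{0\}$. Since $A$ and
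$A^*$ are not semi-Fredholm, there are orthogonal projections $Q$ of infinite rank
for which $\|AQ\|$ is as small as we please. Given $\varepsilon>0$, choose $Q$
such that $\|AQ\|<\varepsilon$ and such that the spectrum of $A(I-Q)$ lies in
$\varepsilon\ovl\D$. Let $N=QNQ$ be a normal operator whose restriction to the
range of $Q$ has spectrum $\varepsilon\ovl\D$. The operator $A(I-Q)+N$ is block
triangular, and both its spectrum and its essential spectrum are equal to
$\varepsilon\ovl\D$. It is covered by the previous case, and its distance from $A$
is less than $2\varepsilon$.
\end{proof}

For $p\ne2$, Theorem \ref{t.main} realizes every picture with connected $K$ on
$H^p$. The converse for such $p$ is the question, raised in \cite{BS}, of whether
the essential spectrum on $H^p$ must be connected. We do not address it here.

\begin{thebibliography}{99}

\bibitem{Ah} L. V. Ahlfors, {\em Complex Analysis}, 3rd ed., McGraw-Hill, New
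York, 1979.

\bibitem{AB} L. Ahlfors and A. Beurling, Conformal invariants and
function-theoretic null-sets, {\em Acta Math.} {\bf 83} (1950), 101--129.

\bibitem{Al} H. Alexander, Projections of polynomial hulls, {\em J. Funct. Anal.}
{\bf 13} (1973), 13--19.

\bibitem{AFHV} C. Apostol, L. A. Fialkow, D. A. Herrero and D. Voiculescu, {\em
Approximation of Hilbert Space Operators, Vol.~II}, Pitman, Boston, 1984.

\bibitem{BS} A. B\"ottcher and B. Silbermann, {\em Analysis of Toeplitz
Operators}, 2nd ed., Springer, Berlin, 2006.

\bibitem{BDF} L. G. Brown, R. G. Douglas and P. A. Fillmore, Unitary equivalence
modulo the compact operators and extensions of $C^*$-algebras, in: {\em Lecture
Notes in Math.} {\bf 345}, Springer, Berlin, 1973, 58--128.

\bibitem{D} R. G. Douglas, {\em Banach Algebra Techniques in Operator Theory},
Academic Press, New York, 1972.

\bibitem{Ga} R. M. Gabriel, Some results concerning the integrals of moduli of
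regular functions along certain curves, {\em Proc. London Math. Soc.} (2) {\bf 28}
(1928), 121--127.

\bibitem{MT} R. A. Mart\'\i nez-Avenda\~no and S. R. Treil, An inverse spectral
problem for Hankel operators, {\em J. Operator Theory} {\bf 48} (2002), 83--93.

\bibitem{Pe} C. M. Pearcy, {\em Some Recent Developments in Operator Theory}, CBMS
Regional Conf. Ser. in Math. {\bf 36}, Amer. Math. Soc., Providence, 1978.

\bibitem{W1} H. Widom, On the spectrum of a Toeplitz operator, {\em Pacific J.
Math.} {\bf 14} (1964), 365--375.

\bibitem{W2} H. Widom, Toeplitz operators on $H_p$, {\em Pacific J. Math.} {\bf
19} (1966), 573--582.

\end{thebibliography}

\end{document}
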